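\documentclass[a4paper,final]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[USenglish]{babel}

\newcommand{\B}{\mathbb{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\lm}{\mathord{\triangleright}}
\newcommand{\rmk}{\mathord{\triangleleft}}
\newcommand{\stC}{\mathsf{C}}
\newcommand{\stO}{\mathsf{O}}
\newcommand{\stA}{\mathsf{A}}
\newcommand{\bSigma}{\boldsymbol{\Sigma}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\setlist{itemsep=3pt,parsep=3pt,topsep=4pt}

\title{All Levels of the Quantifier Alternation Hierarchy over Countable Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

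\begin{document}
\maketitle

\begin{abstract}
A countable word is a countable linear order whose positions carry letters from a finite alphabet. The fragment $\Sigma_n$ of first-order logic allows $n$ blocks of quantifiers, the first of them existential, and $\B\Sigma_n$ denotes its Boolean closure. Our main result solves the membership problem for all of these fragments: given $n$ and a regular language of countable words, it is decidable whether the language is definable in $\Sigma_n$, and whether it is definable in $\B\Sigma_n$. For first-order definable languages we also decide separation at every level. In particular, one can compute the least number of quantifier alternations needed for a given first-order property of labelled linear orders. As a topological consequence, the Borel rank of such a property is computable.
\end{abstract}

\section{Introduction}

How many quantifier alternations does a given property of words need? Over finite words this is the dot-depth problem, which goes back to Cohen and Brzozowski~\cite{CB71}. The hierarchy is infinite~\cite{BK78}, and its levels have been treated one at a time. Place and Zeitoun decided membership for $\B\Sigma_2$ and $\Sigma_3$~\cite{PZ19}, Place for $\Sigma_4$~\cite{Pla18}, and Place and Zeitoun for $\B\Sigma_3$~\cite{PZ24}. An algorithm for all fragments $\Sigma_n$ over finite words was announced in~\cite{BCPS25}; as far as we know this claim has been withdrawn, and we make no use of it.

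For words of length $\omega$, Kufleitner and Walter~\cite{KW15} characterized $\B\Sigma_2$ by an algebraic and a topological condition, both of which are decidable. Independently, Pierron, Place and Zeitoun~\cite{PPZ16} decided membership for $\B\Sigma_2$ and separation for $\Sigma_2$ and $\Sigma_3$. Each of these algorithms calls an algorithm for finite words as a subroutine.

This paper is about words whose positions form an arbitrary countable linear order. By the L\"owenheim--Skolem Theorem, two first-order sentences agree on countable words if and only if they agree on all labelled linear orders. A language of countable words is called \emph{regular} if it is definable in monadic second-order logic. These languages have an algebraic theory~\cite{CCP18}, which has led to membership algorithms for first-order logic~\cite{CS15}, for its two-variable fragment~\cite{MS16}, and for $\B\Sigma_1$~\cite{ASS21}. The work closest to ours in method is due to Selivanov~\cite{Sel02}. He reproved decidability results for low levels by means of preservation theorems and the theorems of Higman and Rabin, and he pointed out that this approach also applies to the theory of labelled linear orders. We are not aware of a membership algorithm for $\B\Sigma_2$, or for any higher level, over countable words.

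Our main result is that membership over countable words is decidable for $\Sigma_n$ and for $\B\Sigma_n$, uniformly in $n$, with or without the successor predicate. For first-order inputs we decide separation as well, and we may restrict attention to any class of words defined by a sentence, for instance to the words indexed by the rationals. The classes of finite words and of $\omega$-words are not of this kind. Our theorem does not cover these two restrictions, and its proof uses none of the algorithms known for them.

A second result concerns topology, which plays a central role in~\cite{KW15}. Landweber~\cite{Lan69} showed how to locate a regular language of $\omega$-words in the Borel hierarchy. The countably infinite words also form a compact space, and in this space the Borel hierarchy is known to match quantifier alternation level by level. We can therefore compute the Borel rank of every first-order property, and we can decide whether it is a Boolean combination of $\bSigma^0_n$ sets.

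The proof is an induction on a more general problem, the solvability of forest-shaped systems of inequalities between words. Two steps alternate. The first step removes one level of the hierarchy, at the price of new binary predicates which describe the short subwords between two positions. This is an analogue of the description of level two by Pin and Straubing~\cite{PS85}. The second step removes the new predicates again without changing the level. It serves the same purpose as the elimination of the successor predicate in~\cite{Str85,PZ20}, and it is the heart of the paper. We cut a word into factors called galaxies, and we replace the infinitely many kinds of galaxies by finitely many. This is done occurrence by occurrence, and a generic choice of the substitutes turns out to respect all levels simultaneously.

Several of our tools are borrowed. The systems generalize the $\Sigma_i$-chains of Place and Zeitoun~\cite{PZ19}, and their shapes are essentially Selivanov's iterated labelled forests, see~\cite{Sel18}. Lemma~\ref{lem:emb} is a version of Keisler's sandwiches~\cite{Kei60} and of the elementary chain theorem. Galaxies are a condensation in the sense of~\cite{Ros82}, and the generic choice adapts the construction of existentially closed and generic structures~\cite{CK90,Rob71}.

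\section{Preliminaries}

\subsection*{Words}
A \emph{word} over a finite alphabet $A$ is a linear order with a labelling $\lambda$ of its positions by letters from $A$. The empty word is allowed and, within proofs, so are uncountable words. The product of a linearly ordered family of words is written $\prod_{i\in I}u_i$. The powers $u^\omega$ and $u^{\omega^*}$ are indexed by the positive and the negative integers, respectively. For positions $p<q$ of $u$, the factor strictly between them is $u(p,q)$.

\subsection*{First-Order logic}
The atomic formulas are $x=y$, $x<y$ and $\lambda(x)=c$. The \emph{$r$-type} of a word is the set of sentences of quantifier depth at most $r$ which it satisfies. A map between words is \emph{elementary} if it preserves all formulas. We use the following classical facts, see~\cite{FV59,Rab69,Ros82}.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} The monadic second-order theory of countable words is decidable. In particular, satisfiability of first-order sentences is decidable, and the finite set of $r$-types is computable.
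\item\label{F2} The $r$-type of $\prod_{i\in I}u_i$ depends only on the word formed by the $r$-types of the~$u_i$, and it can be read off this word by computable first-order sentences. In particular, the $r$-types form a finite monoid.
\item\label{F3} Let $f:w\to w'$ be elementary. Attach words $u_i$ and $u'_{i'}$ to the positions of $w$ and $w'$ such that equally labelled positions get elementarily equivalent words. Then elementary maps $u_i\to u'_{f(i)}$ induce an elementary map $\prod u_i\to\prod u'_{i'}$.
\item\label{F4} If the $r$-type of $z$ is idempotent, then $z^\omega z^{\omega^*}$ has the same $r$-type as $z$.
\end{enumerate}

\subsection*{Frames}
The induction requires letters which are only partially visible to formulas. A \emph{graded set} with $n\geq 0$ levels is a set with preorders $\leq_1,\dots,\leq_n$ such that $x\leq_{j+1}y$ implies $x\equiv_j y$. Here, $x \equiv_j y$ means $x\leq_j y\leq_j x$. A map is \emph{monotone} if it preserves every $\leq_j$. Direct products are ordered componentwise, and different parts of a disjoint union are incomparable.

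A \emph{frame} consists of a finite graded set $A$ of letters and of \emph{predicates} $P_1,\dots,P_m\subseteq A$ such that letters $c\leq_1 c'$ always belong to the same predicates. It is \emph{plain} if $m=0$. A sequence $P_{a_1}\cdots P_{a_k}$ \emph{occurs} in a word if there are positions $p_1<\dots<p_k$ with $\lambda(p_i)\in P_{a_i}$. The \emph{profile} of a word records which sequences of length one or two occur in it, and the word is \emph{full} if all of them do. The profile of $uv$ is determined by the profiles of $u$ and $v$. Over a plain frame every word is full.

For a given frame, $\Sigma_1$ is the closure under $\wedge$, $\vee$ and $\exists$ of $\top$, $\bot$ and the formulas
\[
x=y,\qquad x<y,\qquad c\leq_1\lambda(x),\qquad \text{``$x<y$ and the factor between them has profile $\pi$''.}
\]
The Boolean closure of $\Sigma_j$ is $\B\Sigma_j$. For $j<n$, the fragment $\Sigma_{j+1}$ is the closure under $\wedge$, $\vee$ and $\exists$ of $\B\Sigma_j$ and the formulas $c\leq_{j+1}\lambda(x)$. If the frame is plain and every $\leq_j$ is equality, then these are the usual fragments. Note that $\Sigma_j$ cannot distinguish between letters $c\equiv_j c'$.

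We write $u\leq_j v$ if every $\Sigma_j$ sentence which holds in $u$ also holds in $v$, and similarly for words with distinguished positions. Whenever convenient, we identify elementarily equivalent words. The words over a frame thus form a graded set.

\subsection*{Embeddings}
A \emph{$j$-embedding} $f:u\to v$ is a map on positions which preserves all $\Sigma_j$ formulas, including sentences. Thus, a $1$-embedding is an order embedding which satisfies $\lambda(p)\leq_1\lambda(f(p))$ and preserves the profile between any two positions. A $(j+1)$-embedding is a $j$-embedding which reflects $\Sigma_j$ formulas and satisfies $\lambda(p)\leq_{j+1}\lambda(f(p))$.

\begin{lemma}\label{lem:emb}
\begin{enumerate}[label=(\alph*)]
\item If $(u,\bar p)\leq_j(v,\bar q)$ for possibly infinite tuples $\bar p$ and $\bar q$, then some $j$-embedding of $u$ into an elementary extension of $v$ maps $\bar p$ to $\bar q$.
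\item A $j$-embedding $f:u\to v$ reflects $\Sigma_j$ formulas if and only if there is a $j$-embedding $g:v\to u'$ such that $g\circ f$ is elementary.
\item Consider a well-ordered chain of $j$-embeddings over a plain frame. Label each position of the direct limit by any letter from the $\equiv_j$-class in which its labels eventually lie. Then the maps into the limit are $j$-embeddings.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take the $\Sigma_j$ diagram of $u$ and the elementary diagram of $v$, identifying the constants for $\bar p$ and $\bar q$. Their union is finitely satisfiable because $\Sigma_j$ is closed under $\wedge$ and~$\exists$. Compactness yields the claim.

(b) If $g$ exists, then $f$ clearly reflects $\Sigma_j$. For the converse let $\bar p$ list all positions of~$u$, and apply (a) to $(v,f(\bar p))\leq_j(u,\bar p)$.

(c) The maps into the limit are $1$-embeddings, and they increase labels with respect to $\leq_j$. Suppose that they are $i$-embeddings for some $i<j$. Then the formulas which generate $\Sigma_i$ have the same truth value in the limit as in every stage containing their parameters. Hence, a $\Sigma_i$ formula which holds in the limit holds in some stage. Since the maps of the chain preserve and reflect $\Sigma_i$, it holds in every stage containing its parameters. Therefore the maps into the limit are $(i+1)$-embeddings.
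\end{proof}

Let $B$ be a plain frame, and let $h$ map the letters of $B$ to words over another frame. We extend $h$ to words by substitution. A word $w$ over $B$ is \emph{separated} if any two positions of $h(w)$ which come from different positions of $w$ enclose a full factor. This is a first-order property of $w$. A sentence for it can be computed from the $3$-types of the words $h(b)$, since the $3$-type of a word determines its profile and the possible profiles before and after a position.

\begin{lemma}\label{lem:subst}
Let $h$ be monotone on $B$. If $w\leq_j w'$ and both words are separated, then $h(w)\leq_j h(w')$.
\end{lemma}
\begin{proof}
An \emph{instance} of $w$ is a product $\prod u_i$ over the positions of $w$ such that $u_i$ is elementarily equivalent to $h(\lambda(i))$. By Lemma~\ref{lem:emb}(a) and~\ref{F3} it suffices to prove the following claim. If $f:w\to w'$ is a $j$-embedding of separated words with instances $\prod u_i$ and $\prod u'_{i'}$, then $j$-embeddings $f_i:u_i\to u'_{f(i)}$ induce a $j$-embedding $F$ of the instances.

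For $j=1$, profiles within one factor are preserved by $f_i$, and all other profiles are full on both sides. Now let $f$ and the $f_i$ be $(j+1)$-embeddings. Lemma~\ref{lem:emb}(b) gives $j$-embeddings $g:w'\to w''$ and $g_{f(i)}$ such that $g\circ f$ and all $g_{f(i)}\circ f_i$ are elementary. In particular, $w''$ is separated. For each other position $i'$ of $w'$, Lemma~\ref{lem:emb}(a) gives a $j$-embedding $g_{i'}$ of $u'_{i'}$ into a word equivalent to $h(\lambda(g(i')))$. By induction, these maps induce a $j$-embedding $G$ into an instance of $w''$, and $F$ is a $j$-embedding. The map $G\circ F$ is elementary by~\ref{F3}. Since $F$ increases labels with respect to $\leq_{j+1}$, it is a $(j+1)$-embedding.
\end{proof}

\section{Forests and Systems}

A \emph{forest} is a finite graded set in which, for every $j$, two elements with a common $\leq_j$-upper bound are $\leq_j$-comparable. Thus, the $\equiv_1$-classes of a forest are arranged in rooted trees, and each class is a forest for the remaining preorders. A \emph{system} consists of a frame, a forest $X$ with the same number of levels, and a first-order sentence $\varphi_x$ for each $x\in X$. It is \emph{solvable} if there are words $u_x\models\varphi_x$ such that $x\leq_j y$ implies $u_x\leq_j u_y$. Our aim is to decide solvability.

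In this section, the elements of a graded set carry labels from a fixed finite set. We write $Z\to Z'$ if there is a \emph{homomorphism}, that is, a monotone map which preserves labels. We also need a weaker comparison. A \emph{pattern} is a finite rooted tree with labelled vertices in which every edge has a level. A \emph{realization} in $Z$ assigns to each vertex $t$ an element $z_t$ with the label of $t$, such that $z_t\leq_j z_{t'}$ whenever an edge of level $j$ leads from $t$ to a child $t'$. We write $Z\preceq Z'$ if every pattern realizable in $Z$ is realizable in~$Z'$.

A \emph{simulation} is a relation $S\subseteq Z\times Z'$ between equally labelled elements with two properties: every $z\in Z$ has a partner, and if $z\mathrel S y$ and $z\leq_j z'$, then $z'\mathrel S y'$ for some $y'\geq_j y$. Homomorphisms are simulations, and the existence of a simulation implies $Z\preceq Z'$.

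\begin{lemma}\label{lem:sim}
If $Z\preceq Y$ and $Y$ is finite, then there is a simulation $S\subseteq Z\times Y$.
\end{lemma}
\begin{proof}
Let $z\mathrel S y$ if every pattern realizable with $z$ at the root is realizable with $y$ at the root. For each $y$ which is not a partner of $z$ choose a pattern showing this, and glue these finitely many patterns together at a root with the label of $z$. The resulting pattern $T_z$ is realizable with root $z$, and each of its realizations in $Y$ has a partner of $z$ at the root. Hence $z$ has a partner. If $z\mathrel S y$ and $z\leq_j z'$, attach $T_{z'}$ by an edge of level $j$ to a new root with the label of $z$. A realization with root $y$ provides $y'$.
\end{proof}

\begin{lemma}\label{lem:forest}
\begin{enumerate}[label=(\alph*)]
\item For every finite graded set $Y$ there is a forest $U$ with $U\to Y$ and $Y\preceq U$.
\item If $X$ is a forest, $Y$ is finite, and $X\preceq Y$, then $X\to Y$.
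\item Let $F_1\supseteq F_2\supseteq\cdots$ be sets of forests such that $X\to X'$ and $X'\in F_k$ imply $X\in F_k$. Then the sequence is ultimately constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Each part is an induction on the number of levels, and the case of no levels is trivial.

(a) For every strictly increasing sequence $\kappa=(K_0,\dots,K_s)$ of $\equiv_1$-classes of $Y$, let $U_\kappa$ be a copy of the forest which induction provides for $K_s$. Let $U$ be the union of these copies, with the elements of $U_\kappa$ being $\leq_1$ those of $U_{\kappa'}$ if $\kappa$ is a prefix of $\kappa'$. The homomorphisms $U_\kappa\to K_s$ combine to a homomorphism $U\to Y$, and the simulations of $K_s$ by $U_\kappa$ combine to a simulation of $Y$ by $U$.

(b) Let $S\subseteq X\times Y$ be a simulation. We treat the $\equiv_1$-classes $K$ of $X$ in increasing order. Consider the $\equiv_1$-classes of $Y$ which contain a partner of an element of $K$ and are greater than or equal to the class chosen for the predecessor of $K$, if there is one. Such classes exist because $S$ is a simulation. Choose a maximal one, $K'$. By maximality, every element of $K$ has a partner in $K'$. Hence $S\cap(K\times K')$ is a simulation for $\leq_2,\dots,\leq_n$, and induction yields $K\to K'$. These maps form a homomorphism $X\to Y$.

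(c) It suffices to see that $\to$ is a well-quasi-order on forests. A forest is a finite set of rooted trees whose vertices are labelled by forests with one level less, and a homeomorphic embedding of such labelled trees induces a homomorphism. Thus, the inductive step follows from the theorems of Kruskal~\cite{Kru60} and Higman~\cite{Hig52}, by which finite trees and finite sequences over a well-quasi-order are well-quasi-ordered by embedding.
\end{proof}

A \emph{definable class} is a class $\cK$ of words over a frame, with a labelling such that the words of each label are defined by a first-order sentence. For a forest $X$, the question whether $X\to\cK$ is a system.

\begin{lemma}\label{lem:core}
For every definable class $\cK$ there is a forest $Y$ with $Y\to\cK$ and $\cK\preceq Y$. A forest $X$ satisfies $X\to\cK$ if and only if $X\preceq\cK$. Moreover, the pairs $(X,\cK)$ with $X\not\to\cK$ are recursively enumerable.
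\end{lemma}
\begin{proof}
Enumerate all sentences, including those of the syntactic fragments $\Sigma_j$. Let $\cK_k$ be obtained from $\cK$ by identifying words which have the same label and agree on the first $k$ sentences. In $\cK_k$, let $u\leq_j v$ if, among the first $k$ sentences, those in $\Sigma_j$ are preserved from $u$ to $v$, and those in $\Sigma_i$ with $i<j$ have the same truth value in both. This finite graded set is computable by~\ref{F1}, and the projections $\cK\to\cK_{k+1}\to\cK_k$ are homomorphisms.

If $X\to\cK_k$ for all $k$, then K\H{o}nig's Lemma yields homomorphisms which commute with the projections, and compactness turns them into a homomorphism $X\to\cK$. This proves the last assertion. By Lemma~\ref{lem:forest}(c) there is a $k$ such that every forest with a homomorphism to $\cK_k$ has one to all $\cK_{k'}$, and hence to $\cK$. We obtain $Y$ by applying Lemma~\ref{lem:forest}(a) to $\cK_k$. Finally, $X\preceq\cK\preceq Y$ implies $X\to Y\to\cK$ by Lemma~\ref{lem:forest}(b).
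\end{proof}

We call such a forest $Y$ a \emph{core} of $\cK$. The proof does not tell us how to compute a core, so our procedures will guess it. Accordingly, we say that one kind of systems \emph{reduces} to other kinds if, given a system of the first kind, one can enumerate finite sets of systems of the other kinds with the following property: the given system is solvable if and only if, in at least one of these sets, all systems are solvable. Our reductions are uniform in all parameters.

\section{Removing a Level}

Over a plain frame, the inequalities of level one can be enforced by conditions on the individual words. A word is \emph{simple} if it is a single letter $c$, or if it is a nonempty word over some $D\subseteq A$ in which every letter of $D$ occurs after every position, or in which every letter of $D$ occurs before every position. We denote these three forms by $c$, $D^\rightarrow$ and $D^\leftarrow$. A \emph{shape} is a finite sequence of such symbols, and a word has this shape if it is a product of simple words of the indicated forms.

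\begin{lemma}\label{lem:shape}
Every word has a shape. Over a plain frame, shapes of $u$ and $v$ effectively determine whether $u\leq_1 v$.
\end{lemma}
\begin{proof}
Every nonempty word has a nonempty suffix all of whose nonempty suffixes are simple: take the last letter or, if there is none, a suffix in which only the cofinally occurring letters remain. Symmetrically, it has a simple prefix. Let $u'$ be the union of all prefixes of $u$ which have a shape. If $u'$ is nonempty, then one of these prefixes reaches into the suffix of $u'$ just described. Hence $u'$ has a shape. If $u'\neq u$, we could extend $u'$ by a simple prefix of the remaining word. Thus $u'=u$.

The finite subwords of a word of a given shape form a product of languages $\{\varepsilon,c\}$ and $D^*$. We have $u\leq_1 v$ if and only if every finite subword of $u$ is letterwise $\leq_1$ some subword of $v$. This is an inclusion between regular languages of finite words.
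\end{proof}

Next, we absorb the innermost block of quantifiers into profiles. Let $A$ be a plain frame with $n\geq2$ levels and with two letters $\lm$ and $\rmk$ which are incomparable with all other letters. The frame $A'$ has the same letters, the $n-1$ preorders $\leq_2,\dots,\leq_n$, and the predicates $P_c=\{c'\in A\mid c\leq_1c'\}$ for $c\in A$.

\begin{lemma}\label{lem:jump}
Consider words which begin with $\lm$, end with $\rmk$, and contain these letters nowhere else. A map $f:u\to v$ between such words is a $j$-embedding for $A'$ if and only if it is a $(j+1)$-embedding for $A$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:emb}(b) and induction, it suffices to consider $j=1$. Every $\Sigma_1$ formula for $A'$ is equivalent to a $\Sigma_2$ formula for $A$, which gives one direction. Let $f$ be a $1$-embedding for $A'$. We have to show that it reflects the $\Sigma_1$ formulas for $A$.

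Let $F$ be a finite set of positions of $v$. It suffices to find an order embedding of $F$ into $u$ which inverts $f$ on $F\cap f(u)$ and increases labels with respect to $\leq_1$. After adding finitely many elements of $f(u)$ to $F$, including both ends, we may assume that the elements $q_1<\dots<q_s$ of $F$ between two consecutive elements of $F\cap f(u)$ all determine the same cut $(L,R)$ of $u$. Here, $L$ and $R$ are nonempty. Choose $p\in L$ so large that every predicate which occurs in $L$ after $p$ occurs in $L$ after each position of $L$. Choose $p'\in R$ symmetrically. We may also assume that no element of $f^{-1}(F)$ lies strictly between $p$ and $p'$.

Let $Q_i=P_{\lambda(q_i)}$. Call $i$ \emph{left} if $Q_i$ occurs in $L$ after $p$, and \emph{right} if it occurs in $R$ before~$p'$. The factors $u(p,p')$ and $v(f(p),f(p'))$ have the same profile, so every $i$ is left or right. If $i$ is not left and $i<i'$, then the occurrence of $Q_iQ_{i'}$ in $u(p,p')$ shows that $i'$ is right. Hence, for some $t$, the indices $1,\dots,t$ are left and $t+1,\dots,s$ are right. By the choice of $p$ and $p'$, the sequence $Q_1\cdots Q_s$ occurs in $u(p,p')$. Such an occurrence provides the images of $q_1,\dots,q_s$.
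\end{proof}

\begin{proposition}\label{prp:level}
Systems with $n\geq1$ levels over plain frames reduce to systems with $n-1$ levels.
\end{proposition}
\begin{proof}
Guess a shape for every $x\in X$ such that all inequalities of level one hold. This can be checked by Lemma~\ref{lem:shape}. It remains to find words $u_x\models\varphi_x$ of these shapes which satisfy the inequalities of levels $2,\dots,n$.

Let $\ell\geq 1$ bound the lengths of the shapes. We pass to the alphabet $(A\times\{1,\dots,\ell\})\cup\{\lm,\rmk\}$, where the preorders ignore the second component. The new sentence at $x$ says that the word has the form $\lm u\rmk$ with no marker in $u$, that the first components of $u$ satisfy $\varphi_x$, and that the second components number the factors of a factorization of the guessed shape. This is a first-order condition. The relations $\leq_j$ between words are unaffected: the second components are invisible, quantifiers can be restricted to $u$, and a quantifier over $\lm u\rmk$ can be split into three cases. Now delete the preorder $\leq_1$ from $X$ and, if $n\geq 2$, apply Lemma~\ref{lem:jump}.
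\end{proof}

\section{Removing a Predicate}

Throughout this section we fix a frame $A$ with $n\geq1$ levels and $m\geq1$ predicates, and a number $r\geq3$. We first introduce pieces, for which $m-1$ predicates suffice. Galaxies are sequences of pieces, and between different galaxies the profiles carry no information. The main task is then to replace the galaxies by the letters of a finite plain frame.

\subsection*{Pieces}
Extend $A$ by a disjoint copy $\{\bar c\mid c\in A\}$ of the graded set $A$ and by an incomparable letter $\lm$. The new letters belong to no predicate. Let $a\in\{1,\dots,m\}$, let $u$ be a word over $A$, and let $c\in A$. There are two kinds of \emph{$a$-pieces}:
\begin{itemize}
\item The word $\lm u$ is an \emph{open} $a$-piece if $P_a$ does not occur in $u$. Its \emph{body} is $u$.
\item The word $\lm u\bar c$ is a \emph{closed} $a$-piece if $P_a$ occurs in $uc$ and, for some $b$, the sequence $P_aP_b$ does not occur in $u$. Its \emph{body} is $uc$.
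\end{itemize}
Let $\cP_a$ be the definable class of all $a$-pieces, each labelled by its kind and by the $r$-type of its body. A piece which is $\geq_1$ a closed piece is closed. Hence, only $1$-embeddings can change the kind, and only from open to closed.

\begin{lemma}\label{lem:piece}
The systems $X\to\cP_a$ reduce to systems with $n$ levels and $m-1$ predicates.
\end{lemma}
\begin{proof}
Annotate each letter $c$ of a piece to a triple $(\pi,c,\sigma)$. Here, $\pi$ is the profile before its position, and $\sigma$ is the profile after its position if the piece is closed. In an open piece we set $\sigma={?}$. Triples with $c\in P_a$ and $\sigma={?}$ do not arise and are excluded from the alphabet. Let $(\pi,c,\sigma)\leq_j(\pi',c',\sigma')$ if $\pi=\pi'$, $c\leq_jc'$, and either $\sigma=\sigma'$, or $j=1$ and $\sigma={?}$.

Each triple of a closed piece determines the profile of the piece, and thereby the least $b$ such that $P_aP_b$ does not occur. (For triples which admit no such $b$, put $b=a$.) We merge $P_a$ into $P_b$: for $d\neq a$, the new predicate $Q_d$ contains a triple if $c\in P_d$, or if $c\in P_a$ and $b=d$. This defines a frame with $m-1$ predicates, and the correctly annotated pieces are first-order definable. We claim that both frames give the same $j$-embeddings between pieces.

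An old $1$-embedding preserves $\pi$, and it preserves $\sigma$ and $b$ if its domain is closed. Thus it is a new $1$-embedding. For the converse we recover the old profile of the factor between positions $p<q$ from its new profile, the old predicates of $p$ and $q$, and their annotations. We use $\sigma$ and $b$ only if $P_a$ occurs before $q$, in which case the piece is closed.

If $P_a$ does not occur before $q$, then it does not occur in the factor, and there each $P_d$ with $d\neq a$ agrees with $Q_d$. If $P_a$ occurs at or before $p$, then $P_b$ does not occur in the factor; there, $P_a$ agrees with $Q_b$ if $b\neq a$, and $P_d$ agrees with $Q_d$ for $d\notin\{a,b\}$.

In the remaining case $P_a$ occurs in the factor, and every position in $P_a$ lies after $p$. Every position in $P_b$ is less than or equal to every position in $P_a$, so it lies before $q$. Consequently, a sequence beginning with $P_a$ occurs in the factor if and only if it occurs before $q$, and a sequence ending with $P_b$ occurs in the factor if and only if it occurs after~$p$. Sequences involving neither $a$ nor $b$ are read off the new profile. Further sequences exist only if $b\neq a$. Within the factor, and for $d\notin\{a,b\}$, we then have:
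\begin{align*}
P_dP_a \text{ occurs} &\;\Longleftrightarrow\; Q_dQ_b \text{ occurs},\\
P_bP_d \text{ occurs} &\;\Longleftrightarrow\; P_b \text{ and } Q_bQ_d \text{ occur},\\
P_bP_a \text{ occurs} &\;\Longleftrightarrow\; P_b \text{ and } Q_bQ_b \text{ occur}.
\end{align*}
This proves the claim for $j=1$. The annotations are definable, so both frames have the same elementary maps. Moreover, old $2$-embeddings preserve the kind of a piece and thus all annotations. Hence the claim follows for all $j$ by Lemma~\ref{lem:emb}(b).
\end{proof}

For a graded set $Z$, let $Z^\square$ be $Z$ with a new element $\square$, called \emph{absent}. It lies strictly below all other elements for $\leq_1$, and it is incomparable with them at higher levels. Its body is the empty word.

\subsection*{Galaxies}
For positions $p$ and $q$ of a word $u$ over $A$, we write $p\sim q$ if for some $k$ the sequence $(P_1\cdots P_m)^k$ does not occur between them. This is an equivalence relation with convex classes, which we call \emph{galaxies}. Reversing the word does not change them. Positions in different galaxies enclose a full factor.

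Let $a_i\in\{1,\dots,m\}$ be congruent to $i$ modulo $m$. A \emph{subdivision} at $p$ is a finite or infinite sequence $p=p_0<p_1<\cdots$ such that, for each of its indices $i\geq1$, the word $\lm\,u(p_{i-1},p_i)\,\overline{\lambda(p_i)}$ is a closed $a_i$-piece. This is its $i$-th piece. A subdivision is \emph{complete} if it is infinite or cannot be prolonged. If a complete subdivision ends with $p_k$, then its next piece is the open $a_{k+1}$-piece $\lm E$, where $E$ is the longest factor directly after $p_k$ in which $P_{a_{k+1}}$ does not occur. All later pieces are absent.

\begin{lemma}\label{lem:galaxy}
Fix a complete subdivision at a position $p$ of $u$, and let $f:u\to v$ be a $j$-embedding.
\begin{enumerate}[label=(\alph*)]
\item The product of the bodies of the pieces is the part of the galaxy of $p$ after $p$.
\item The image of the subdivision extends to a complete subdivision at $f(p)$. For each~$i$, the $i$-th piece in $u$ is $\leq_j$ the $i$-th piece in $v$, as elements of $\cP_{a_i}^\square$.
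\item We have $p\sim q$ if and only if $f(p)\sim f(q)$.
\item If $f$ is elementary, then the galaxies of $p$ and $f(p)$ have the same $r$-type.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Neither the factors $u(p_{i-1},p_i)$ nor $E$ are full, so all bodies lie in the galaxy. If the subdivision is infinite, then every $(P_1\cdots P_m)^k$ occurs in their product, and no later position belongs to the galaxy. Let it end with $p_k$, and suppose that the part $R$ of the galaxy after $p_k$ and $E$ is nonempty. If each position of $R$ were preceded within $R$ by every predicate, then all powers of $P_1\cdots P_m$ would occur between $p_k$ and any position of $R$, which is impossible. Hence there are $q\in R$ and $b$ such that $P_b$ does not occur in $R$ before $q$. Then $P_{a_{k+1}}P_b$ does not occur in $u(p_k,q)$, and $q$ prolongs the subdivision by the maximality of $E$. This is a contradiction.

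(b) The image is a subdivision since $f$ preserves profiles and predicates. Extend it to a complete one. For $j=1$, the map $f$ induces $1$-embeddings of the closed pieces. It maps $E$ into the unmarked part of the next piece, because $P_{a_{k+1}}$ occurs neither at a position of $f(E)$ nor between $f(p_k)$ and such a position. For $j\geq2$ the image is already complete, since the existence of a prolongation is a $\Sigma_1$ property of $p_k$. Corresponding pieces are then defined by the same $\Sigma_1$ formula with parameters $p_i$ and $f(p_i)$, respectively. Relativizing a $\Sigma_j$ sentence to a piece therefore gives a $\Sigma_j$ formula, which $f$ preserves.

(c) Let $p<q$. If $p\sim q$, then $q$ lies in a piece by (a), and so does $f(q)$ by the proof of~(b). If $p\not\sim q$, then $f(p)\not\sim f(q)$ because $f$ preserves occurrences.

(d) Here the image of the subdivision is complete, and corresponding pieces are elementarily equivalent. The same holds in the reversed words. Now use (a) and~\ref{F2}.
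\end{proof}

Let $\Omega$ be the graded set of all pairs $(u,p)$ of a word over $A$ and one of its positions, up to elementary equivalence. We label $(u,p)$ by the $r$-type of the galaxy of $p$. This is well defined by Lemma~\ref{lem:galaxy}(d), since elementarily equivalent pairs have a common elementary extension.

\subsection*{Codes}
Suppose that we are given forests $Y_1,\dots,Y_m$ with homomorphisms $Y_a\to\cP_a$. Each element of $Y_a$ then stands for a piece, so it is open or closed and has a body. Form the disjoint union of $A$, the sets $Y_a^\square$, and a \emph{mirrored} copy of each $Y_a^\square$. The body of a letter is the letter itself, and mirrored elements stand for reversed pieces with reversed bodies.

A \emph{code} is a $\Z$-indexed sequence over this union which is ultimately periodic in both directions and satisfies two conditions: all entries after an unmirrored open or absent entry are absent, and all entries before a mirrored open or absent entry are absent. Codes are ordered componentwise. For a code $s$, let $h(s)$ be the product of the bodies of its entries.

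\begin{lemma}\label{lem:code}
The map $h$ is monotone.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:emb}(a) and~\ref{F2} it suffices to show that entrywise $j$-embeddings, between sequences of pieces and letters obeying the two conditions, induce a $j$-embedding of the products. Let $j=1$. Profiles within one entry are preserved. Consider positions $p<q$ in different entries. The entry of $p$ is a letter, or closed, or mirrored. In the last two cases the piece has a marked letter at its right end. Hence the profile of the part of the body after $p$ is preserved, and the symmetric statement holds for $q$. The entries in between are letters or closed, so the profiles of their bodies are preserved, too.

Given $(j+1)$-embeddings, we apply Lemma~\ref{lem:emb}(b) to each entry. The resulting maps induce a $j$-embedding by induction, and the composite map is elementary by~\ref{F3}.
\end{proof}

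We view a finite set $B$ of codes as a plain frame. Let $\cK_B$ be the class of separated words $w$ over $B$, each labelled by the $r$-type of $h(w)$. By~\ref{F1} and~\ref{F2} this is a definable class, and its definition can be computed from $B$ and the labelled forests $Y_a$. It does not depend on the choice of the homomorphisms.

We want to imitate all galaxies with finitely many codes. The next lemma provides places, at bounded distances, where a galaxy can be cut open.

\begin{lemma}\label{lem:window}
Let $Z$ be a finite graded set with labels in a finite semigroup $H$, and label each tuple over $Z$ by the product of the labels of its components. There are $K,k_2\geq1$ and $k_1,k_3\geq 0$ such that $Z^K\preceq Z'$, where
\[
Z'=\{\,xzy \mid x\in Z^{k_1},\ z\in Z^{k_2},\ y\in Z^{k_3},\ \text{the label of $z$ is idempotent}\,\}.
\]
\end{lemma}
\begin{proof}
Let $F_k$ consist of the forests $X$ with $X\to Z^{k'}$ for some $k'\geq k$. By Lemma~\ref{lem:forest}(c) this sequence is constant from some $K$ on. Lemma~\ref{lem:forest}(a) gives a forest $U$ with $Z^K\preceq U$ and $U\to Z^K$. Then $U\in F_K$, so there are homomorphisms $U\to Z^k$ for arbitrarily large~$k$. The labels in the $k$ components form a sequence of length $k$ in the finite semigroup $H^U$. If $k$ is large, Ramsey's Theorem yields a nonempty factor of this sequence with an idempotent product. Hence $U\to Z'$ for suitable $k_1,k_2,k_3$.
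\end{proof}

\begin{lemma}\label{lem:finite}
Let $Y_a$ be a core of $\cP_a$ for each $a$. There is a finite set $B$ of codes such that $\Omega\preceq\cK_B$.
\end{lemma}
\begin{proof}
Give closed, open and absent entries the \emph{status} $\stC$, $\stO$ and $\stA$, respectively. Together with a zero these form a semigroup, with $\stC\stC=\stC$, $\stC\stO=\stO\stA=\stO$, $\stA\stA=\stA$, and all other products zero. Let $Z=Y_1^\square\times\dots\times Y_m^\square$. We label an element by the product of the statuses and the $r$-type of the product of the bodies of its entries. Take $K$ and $Z'$ from Lemma~\ref{lem:window}.

Consider a realization $(u_t,p_t)$ of a pattern in $\Omega$. Working from the root and using Lemma~\ref{lem:emb}(a), we may assume that each edge of level $j$ comes with a $j$-embedding which respects the distinguished positions. Again working from the root, choose complete subdivisions as in Lemma~\ref{lem:galaxy}(b). For fixed $i$, the $i$-th pieces satisfy the inequalities of the pattern, and the vertices where they are not absent form a union of complete subtrees. Since $\cP_{a_i}\preceq Y_{a_i}$, we can replace these pieces by equally labelled elements of $Y_{a_i}$ which satisfy the same inequalities.

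Cut the resulting sequence at each vertex into windows of $mK$ entries. For fixed $\ell\geq 1$, the $\ell$-th windows realize a pattern in $Z^K$. We replace them by a realization $x_\ell^tz_\ell^ty_\ell^t$ of this pattern in $Z'$. At each vertex the statuses of the entries still form the sequence $\stC^\omega$ or a sequence in $\stC^*\stO\stA^\omega$. The status of $z_\ell^t$ is a nonzero idempotent, so it is $\stC$ or $\stA$. Now replace every $z_\ell^t$ by $(z_\ell^t)^\omega(z_\ell^t)^{\omega^*}$. By~\ref{F2} and~\ref{F4}, none of these replacements changes the $r$-type of the product of the bodies.

We cut in the middle of each $(z_\ell^t)^\omega(z_\ell^t)^{\omega^*}$. This leaves an initial part $x_1^t(z_1^t)^\omega$ and the sequences
\[
s_\ell^t=(z_\ell^t)^{\omega^*}\,y_\ell^t\,x_{\ell+1}^t\,(z_{\ell+1}^t)^\omega\qquad(\ell\geq1),
\]
indexed such that $(z_\ell^t)^{\omega^*}$ occupies the negative integers. If $z_\ell^t$ has status $\stA$, then all entries of $s_\ell^t$ are absent and we discard it. The others are codes. Treat the part of the galaxy before $p_t$ in the same way, using the reversed words and mirrored entries; this gives codes $s_\ell^t$ with $\ell\leq-1$. The two initial parts, with $\lambda(p_t)$ between them at index $0$, form a code $s_0^t$. All these codes lie in a finite set $B$ which depends only on $A$ and $Z'$.

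Let $w_t$ be the word formed by the codes $s_\ell^t$ which were not discarded. Then $h(w_t)$ has the $r$-type of the galaxy of $p_t$. Wherever two codes of $w_t$ meet, the first one ends with the $\omega$-th power of a tuple of status $\stC$, and the bodies of such a tuple contain all predicates. Thus $w_t$ is separated.

Finally, consider an edge of level $j$ from $t$ to $t'$. If $s_\ell^t$ is kept, then $s_\ell^{t'}$ is kept and $s_\ell^t\leq_js_\ell^{t'}$. This gives a $1$-embedding $w_t\to w_{t'}$. For $j\geq2$ the statuses at $t$ and $t'$ agree, so the map is bijective. As it increases labels with respect to $\leq_j$, it is then a $j$-embedding. Hence the words $w_t$ realize the pattern in $\cK_B$.
\end{proof}

\subsection*{Generic lifts}
Lemma~\ref{lem:finite} imitates one galaxy along one pattern. We now have to do this for all galaxies of a word at once. The difficulty is that an inequality $u\leq_jv$ with $j\geq2$ matches galaxies back and forth between the two words.

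Let $Y$ be a finite graded set, viewed as a plain frame, and let $S\subseteq\Omega\times Y$ be a simulation. A \emph{lift} $\xi$ of a word $u$ assigns to each galaxy $G$ of $u$ a letter $\xi(G)\in Y$ such that $(u,p)\mathrel S\xi(G)$ for some $p\in G$. The galaxies, ordered as in $u$ and labelled by $\xi$, form a word $w(\xi)$ over $Y$. Every word has a lift.

\begin{lemma}\label{lem:lift}
Let the words $u_t$ satisfy the inequalities of a pattern. Then there are lifts $\xi_t$ of elementary extensions of the $u_t$ such that the words $w(\xi_t)$ satisfy the same inequalities.
\end{lemma}
\begin{proof}
Let $\xi$ and $\eta$ be lifts of $u$ and $v$. By Lemma~\ref{lem:galaxy}(c), a $1$-embedding $f:u\to v$ induces an order embedding $\hat f:w(\xi)\to w(\eta)$. We call $f$ a \emph{$j$-morphism} from $\xi$ to $\eta$ if both $f$ and $\hat f$ are $j$-embeddings. It is a \emph{$j$-extension} if, in addition, $f$ is elementary.

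Every lift is \emph{$0$-generic}. A lift $\xi$ is \emph{$j$-generic} if it is $(j-1)$-generic and if $\hat f$ reflects $\Sigma_j$ for every $j$-extension $f$ from $\xi$ to a $(j-1)$-generic lift. Whether a lift of a given word is $j$-generic depends only on the $\equiv_j$-classes of its letters. We prove two claims for $1\leq j\leq n$.

\smallskip
\emph{Claim 1. Every $(j-1)$-generic lift has a $j$-extension to a $j$-generic lift.}

Consider a well-ordered chain of $j$-extensions between $(j-1)$-generic lifts. The underlying words form an elementary chain, and the galaxies of its limit are the limits of the galaxies. Give each of them a letter which it carries at a stage after which the $\equiv_j$-class of its letter no longer changes. The position which witnesses this letter remains a witness, so we obtain a lift. By Lemma~\ref{lem:emb}(c), the maps into the limit are $j$-extensions.

The limit is $(j-1)$-generic. Indeed, let $1\leq i<j$, and suppose that a $\Sigma_i$ formula with galaxies as parameters holds after an $i$-extension of the limit to an $(i-1)$-generic lift. The parameters come from some stage. This stage is $i$-generic, so the formula holds there, and hence in the limit.

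Starting with the given lift, well-order all $\Sigma_j$ formulas with parameters among its galaxies and treat them in turn. If the current formula can be made true by a $j$-extension to a $(j-1)$-generic lift, perform such an extension. At limit steps, and at the end, take limits as above. Repeat this process $\omega$ times, and let $\xi$ be the limit. Suppose that a $\Sigma_j$ formula with parameters from $w(\xi)$ holds after a $j$-extension of $\xi$ to a $(j-1)$-generic lift. This formula was treated at some step. A suitable extension existed at that step, so the formula was made true, and it remained true. Thus $\xi$ is $j$-generic.

\smallskip
\emph{Claim 2. Let $\xi$ be a $(j-1)$-generic lift of $u$, and let $f:u\to v$ be a $j$-embedding. After replacing $v$ by an elementary extension, there is a $(j-1)$-generic lift $\eta$ of $v$ such that $f$ is a $j$-morphism from $\xi$ to $\eta$.}

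For every position $p$ we have $(u,p)\leq_j(v,f(p))$. Since $S$ is a simulation,
\begin{equation}\label{eq:step}
\text{each galaxy $\hat f(G)$ admits a letter which is $\geq_j\xi(G)$.}
\end{equation}
For $j=1$ we use these letters and choose the remaining ones arbitrarily.

Assume the claim for $j$. Let $\xi$ be $j$-generic and let $f$ be a $(j+1)$-embedding. By induction and Claim~1, we may assume that $v$ has a $j$-generic lift $\eta$ for which $f$ is a $j$-morphism. Passing to elementary extensions of $v$ has kept $f$ a $(j+1)$-embedding. Hence Lemma~\ref{lem:emb}(b) gives a $j$-embedding $g:v\to u'$ such that $g\circ f$ is elementary. By induction again, we may assume that $g$ is a $j$-morphism from $\eta$ to a $(j-1)$-generic lift of $u'$. Now $g\circ f$ is a $j$-extension of the $j$-generic lift $\xi$, so $\hat g\circ\hat f$ reflects $\Sigma_j$. Since $\hat g$ preserves $\Sigma_j$, the map $\hat f$ reflects $\Sigma_j$.

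In particular, $\eta(\hat f(G))\equiv_j\xi(G)$ for every galaxy $G$ of $u$. Using~\eqref{eq:step} at level $j+1$, replace the letter of $\hat f(G)$ by one which is $\geq_{j+1}\xi(G)$. This does not change its $\equiv_j$-class. Therefore $\eta$ stays $j$-generic, and $\hat f$ still preserves and reflects $\Sigma_j$. Thus $\hat f$ is now a $(j+1)$-embedding, which proves the claim.

\smallskip
At the root of the pattern we take any lift and make it $n$-generic by Claim~1. Suppose that $\xi_t$ is $n$-generic and that an edge of level $j$ leads to $t'$. By Lemma~\ref{lem:emb}(a) and Claim~2, there is a $j$-morphism from $\xi_t$ to a $(j-1)$-generic lift of an elementary extension of $u_{t'}$. We apply Claim~1 at the levels $j,\dots,n$ to obtain an $n$-generic lift $\xi_{t'}$. All these extensions are $j$-morphisms, so $w(\xi_t)\leq_jw(\xi_{t'})$.
\end{proof}

\begin{proposition}\label{prp:predicate}
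Systems with $n\geq1$ levels and $m\geq1$ predicates reduce to systems with $n$ levels and fewer than $m$ predicates.
\end{proposition}
\begin{proof}
Let $r\geq3$ bound the quantifier depths of the sentences $\varphi_x$, and let $\cW$ be the class of all words over $A$, labelled by their $r$-types. After guessing an $r$-type for each element of~$X$, the question is whether $X\to\cW$. We show that this holds if and only if there are labelled forests $Y_1,\dots,Y_m$ and a finite set $B$ of codes such that
\begin{equation}\label{eq:cert}
Y_a\to\cP_a\ \text{ for all } a\qquad\text{and}\qquad X\to\cK_B.
\end{equation}
This suffices: the candidates can be enumerated, Lemma~\ref{lem:piece} applies to the first $m$ systems, and the last system is over a plain frame.

If~\eqref{eq:cert} holds, then $h:\cK_B\to\cW$ is a homomorphism by Lemmas~\ref{lem:code} and~\ref{lem:subst}. Hence $X\to\cW$.

For the converse, choose $Y_a$ and $B$ as in Lemma~\ref{lem:finite}. Let $Y$ be a core of $\cK_B$, with a homomorphism $g:Y\to\cK_B$. Then $\Omega\preceq Y$, and Lemma~\ref{lem:sim} gives a simulation $S\subseteq\Omega\times Y$. Given a realization $u_t$ of a pattern in $\cW$, take lifts $\xi_t$ as in Lemma~\ref{lem:lift} and put $v_t=g(w(\xi_t))$. Since the frame $B$ is plain, Lemma~\ref{lem:subst} applies to the substitution $g$ without restriction. Thus the words $v_t$ satisfy the inequalities of the pattern.

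The word $h(v_t)$ arises from an elementary extension of $u_t$ by replacing each galaxy $G$ with the word $h(g(\xi_t(G)))$, which has the same $r$-type as $G$. Hence $h(v_t)$ has the $r$-type of $u_t$. Since $r\geq3$, positions in the substitutes of different galaxies still enclose a full factor. Each word $g(y)$ is separated, and therefore so is $v_t$. This shows $\cW\preceq\cK_B$. Now $X\to\cW$ implies $X\preceq\cK_B$, and Lemma~\ref{lem:core} yields $X\to\cK_B$.
\end{proof}

\section{The fragments $\Sigma_n$ and $\B\Sigma_n$}

The two reductions can now be played off against each other.

\begin{theorem}\label{thm:systems}
It is decidable whether a given system is solvable.
\end{theorem}
\begin{proof}
A system with no levels is solvable if and only if each of its sentences is satisfiable, which is decidable by~\ref{F1}. Every other system is covered by Proposition~\ref{prp:level} or Proposition~\ref{prp:predicate}, and both decrease the pair $(n,m)$ lexicographically. By induction, a system is solvable if and only if it is the root of a finite tree of reductions whose leaves are solvable systems with no levels. Hence the solvable systems are recursively enumerable. So are the unsolvable ones, by Lemma~\ref{lem:core} applied to the finitely many choices of $r$-types for the elements of the forest.
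\end{proof}

We return to an ordinary alphabet $\Gamma$ and to the usual fragments. A sentence \emph{separates} $L$ from $K$ if it holds in all words of $L$ and in no word of $K$. An \emph{existential monadic} sentence has the form $\exists X_1\cdots\exists X_k\,\varphi$ with set variables $X_i$ and first-order $\varphi$; the case $k=0$ is included. To handle all regular languages we need one known result.

\begin{theorem}[\cite{CS15}]\label{thm:fo}
It is decidable whether a given regular language of countable words is first-order definable.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $n\geq1$ and let $\mathcal F$ be $\Sigma_n$ or $\B\Sigma_n$, over the signature $[<]$ or $[<,{+}1,\min,\max]$. The following problems are decidable, uniformly in $n$.
\begin{enumerate}
\item Given languages $L$ and $K$ of countable words by existential monadic sentences, is $L$ separated from $K$ by a sentence in $\mathcal F$?
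\item Given a regular language of countable words, is it definable in $\mathcal F$?
\end{enumerate}
In particular, the least $n$ such that a given first-order sentence is equivalent to a $\Sigma_n$ sentence over all labelled linear orders is computable.
\end{theorem}
\begin{proof}
We start with the first problem and the signature $[<]$. We may assume that both sentences quantify $k$ sets, so that their first-order parts $\varphi$ and $\psi$ are sentences over the alphabet $A=\Gamma\times\{0,1\}^k$. Make $A$ a plain frame in which every $\leq_j$ is equality of the first components. Its fragments are the usual fragments over $\Gamma$.

The fragment $\mathcal F$ is closed under $\wedge$ and $\vee$. By compactness and the L\"owenheim--Skolem Theorem, a separator therefore exists if and only if for all words $u\models\varphi$ and $v\models\psi$ some sentence of $\mathcal F$ holds in $u$ and fails in $v$. Thus there is no separator if and only if there are such words with $u\leq_nv$ in the case of $\Sigma_n$, and with $u\equiv_nv$ in the case of~$\B\Sigma_n$. Both conditions are systems on a forest with two elements, and Theorem~\ref{thm:systems} applies.

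For the larger signature, add two components to the letters which mark the first and the last position. They are compared by equality, and their correctness is added to $\varphi$ and $\psi$. We use the single predicate $P_1=A$. A profile then says whether there are zero, one, or at least two positions in between. Hence the $\Sigma_1$ formulas of this frame are equivalent to the existential formulas with successor, and conversely. The higher levels then agree as well.

For the second problem, we first apply Theorem~\ref{thm:fo}. If the language is first-order definable, we find a defining sentence $\varphi$ by exhaustive search and~\ref{F1}. It remains to ask whether $\varphi$ can be separated from $\neg\varphi$.
\end{proof}

Let $\chi$ be an existential monadic sentence. By separating $\chi\wedge\varphi$ from $\chi\wedge\neg\varphi$, we can also decide whether a first-order sentence $\varphi$ is equivalent to a sentence of $\mathcal F$ on the models of $\chi$. This covers the words indexed by the rationals, the discrete words, and the infinite words. Indeed, a word is infinite if and only if it has a nonempty set of positions without a maximum or without a minimum.

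We turn to topology, using the signature $[<]$. The words whose set of positions is $\N$, with an arbitrary linear order, form a closed subspace of $\{0,1\}^{\N\times\N}\times\Gamma^\N$. Let $\Mod(\varphi)$ be the set of models of $\varphi$ in this space. As usual, $\bSigma^0_1$ denotes the open sets and $\bSigma^0_{n+1}$ the countable unions of complements of $\bSigma^0_n$ sets. The equivalences in the next theorem follow from known model theory; the new point is that they are effective.

\begin{theorem}\label{thm:borel}
Let $\varphi$ be a first-order sentence and $n\geq 1$. Then $\Mod(\varphi)$ is in $\bSigma^0_n$ if and only if $\varphi$ is equivalent to a $\Sigma_n$ sentence on all infinite words. Moreover, the following are equivalent:
\begin{enumerate}
\item\label{b:1} $\varphi$ is equivalent to a $\B\Sigma_n$ sentence on all infinite words.
\item\label{b:2} $\Mod(\varphi)$ is a Boolean combination of $\bSigma^0_n$ sets.
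\item\label{b:3} Both $\Mod(\varphi)$ and its complement are in $\bSigma^0_{n+1}$.
\end{enumerate}
All these properties are decidable. In particular, the Borel rank of $\Mod(\varphi)$ is computable.
\end{theorem}
\begin{proof}
A $\Sigma_n$ sentence clearly defines a $\bSigma^0_n$ set. Conversely, Vaught~\cite{Vau74} showed that every $\bSigma^0_n$ set which is closed under isomorphism is defined by a $\Sigma_n$ sentence of the infinitary logic $L_{\omega_1\omega}$. By the L\"owenheim--Skolem Theorem for this logic, such a sentence for $\Mod(\varphi)$ is equivalent to $\varphi$ on all infinite words. Harrison-Trainor and Kretschmer~\cite{HK22} proved that a first-order formula which is equivalent to an infinitary $\Sigma_n$ formula in all models of a first-order theory is equivalent there to a finitary $\Sigma_n$ formula. Applied to the theory of infinite words, this gives the first assertion.

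``\ref{b:1} $\Rightarrow$ \ref{b:2}'' and ``\ref{b:2} $\Rightarrow$ \ref{b:3}'' are immediate.

``\ref{b:3} $\Rightarrow$ \ref{b:1}'': We use a classical chain argument, cf.~\cite{CK90}. By the first assertion, both $\varphi$ and $\neg\varphi$ are equivalent to $\Sigma_{n+1}$ sentences on infinite words. By compactness it suffices to show that infinite words $u\equiv_nv$ agree on $\varphi$. Lemma~\ref{lem:emb}(a) yields a chain $u_0\to u_1\to\cdots$ of $n$-embeddings whose members are elementarily equivalent to $u$ and to $v$ in turn. Let $w$ be its limit. By Lemma~\ref{lem:emb}(c), a $\Sigma_n$ formula with parameters holds in $w$ if and only if it holds in some $u_i$, and then it holds in all later ones. Thus every $\B\Sigma_n$ formula which holds in $w$ holds in almost all $u_i$. It follows that $w\leq_{n+1}u$ and $w\leq_{n+1}v$. Hence both $u$ and $v$ agree with $w$ on $\varphi$.

Decidability follows from Theorem~\ref{thm:main}, relativized to infinite words.
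\end{proof}

\begin{example}
Let $\varphi$ be the sentence $\forall x\exists y\,(x\leq y\wedge\lambda(y)=a)$. On nonempty finite words it says that the last letter is $a$, which can also be expressed in $\Sigma_2$. Now consider $u=(ab)^\omega$ and $v=(ab)^\omega(ab)^{\omega^*}$. Every finite word over $\{a,b\}$ is a subword of each nonempty suffix of $u$, so the inclusion of $u$ into $v$ reflects $\Sigma_1$. Hence $u\leq_2v$. Since $\varphi$ holds in $u$ and fails in $v$, it is not definable in $\Sigma_2$ over countable words, and $\Mod(\varphi)$ is not in $\bSigma^0_2$. The level of a sentence can thus be higher over countable words than over finite words.
\end{example}

\section{Summary and Open Problems}

We have shown that every level of the quantifier alternation hierarchy has a decidable membership problem over countable words, and that the Borel rank of a first-order property of such words is computable. Both results come from one decision procedure for forest-shaped systems. It trades a block of quantifiers for finitely many predicates, and then trades the predicates for a larger alphabet.

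The procedure searches for certificates whose existence rests on Kruskal's Theorem, and we have obtained no bound on its running time. It would be interesting to know the complexity of a fixed level when the input is a finite algebra.

Our separation algorithm accepts existential monadic sentences only. We leave open whether separation is decidable for arbitrary regular languages of countable words. A positive answer would include finite words, $\omega$-words and ordinals as special cases. The present proof leaves these classes in two places: Lemma~\ref{lem:finite} opens gaps, and Lemma~\ref{lem:lift} takes limits of chains. Finally, one may ask whether Theorem~\ref{thm:borel} has an extension to monadic second-order sentences, that is, whether one can decide if a regular language of countable words is Borel and compute its rank.

\begin{thebibliography}{99}

\bibitem{ASS21}
Bharat Adsul, Saptarshi Sarkar, and A.~V. Sreejith.
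\newblock First-order logic and its infinitary quantifier extensions over countable words.
\newblock arXiv:2107.01468, 2021.

\bibitem{BCPS25}
Corentin Barloy, Micha\"el Cadilhac, Charles Paperman, and Howard Straubing.
\newblock The alternation hierarchy of first-order logic on words is decidable.
\newblock arXiv:2501.14899, 2025.

\bibitem{BK78}
Janusz~A. Brzozowski and Robert Knast.
\newblock The dot-depth hierarchy of star-free languages is infinite.
\newblock {\em J.\ Comput.\ Syst.\ Sci.}, 16(1):37--55, 1978.

\bibitem{CCP18}
Olivier Carton, Thomas Colcombet, and Gabriele Puppis.
\newblock An algebraic approach to MSO-definability on countable linear orderings.
\newblock {\em J.\ Symb.\ Log.}, 83(3):1147--1189, 2018.

\bibitem{CK90}
C.~C. Chang and H.~Jerome Keisler.
\newblock {\em Model Theory}.
\newblock North-Holland, third edition, 1990.

\bibitem{CB71}
Rina~S. Cohen and Janusz~A. Brzozowski.
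\newblock Dot-depth of star-free events.
\newblock {\em J.\ Comput.\ Syst.\ Sci.}, 5(1):1--16, 1971.

\bibitem{CS15}
Thomas Colcombet and A.~V. Sreejith.
\newblock Limited set quantifiers over countable linear orderings.
\newblock In {\em ICALP 2015, Proceedings}. Springer, 2015.

\bibitem{FV59}
Solomon Feferman and Robert~L. Vaught.
\newblock The first order properties of products of algebraic systems.
\newblock {\em Fund.\ Math.}, 47:57--103, 1959.

\bibitem{HK22}
Matthew Harrison-Trainor and Miles Kretschmer.
\newblock Infinitary logic has no expressive efficiency over finitary logic.
\newblock arXiv:2209.05615, 2022.

\bibitem{Hig52}
Graham Higman.
\newblock Ordering by divisibility in abstract algebras.
\newblock {\em Proc.\ London Math.\ Soc.\ (3)}, 2:326--336, 1952.

\bibitem{Kei60}
H.~Jerome Keisler.
\newblock Theory of models with generalized atomic formulas.
\newblock {\em J.\ Symb.\ Log.}, 25(1):1--26, 1960.

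\bibitem{Kru60}
Joseph~B. Kruskal.
\newblock Well-quasi-ordering, the tree theorem, and Vazsonyi's conjecture.
\newblock {\em Trans.\ Amer.\ Math.\ Soc.}, 95:210--225, 1960.

\bibitem{KW15}
Manfred Kufleitner and Tobias Walter.
\newblock Level two of the quantifier alternation hierarchy over infinite words.
\newblock arXiv:1509.06207, 2015.

\bibitem{Lan69}
Lawrence~H. Landweber.
\newblock Decision problems for $\omega$-automata.
\newblock {\em Math.\ Syst.\ Theory}, 3(4):376--384, 1969.

\bibitem{MS16}
Amaldev Manuel and A.~V. Sreejith.
\newblock Two-variable logic over countable linear orderings.
\newblock In {\em MFCS 2016, Proceedings}, LIPIcs, 2016.

\bibitem{PPZ16}
Th\'eo Pierron, Thomas Place, and Marc Zeitoun.
\newblock Quantifier alternation for infinite words.
\newblock In {\em FoSSaCS 2016, Proceedings}. Springer, 2016. arXiv:1511.09011.

\bibitem{PS85}
Jean-\'Eric Pin and Howard Straubing.
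\newblock Monoids of upper triangular matrices.
\newblock In {\em Semigroups}, volume~39 of {\em Colloq.\ Math.\ Soc.\ J\'anos Bolyai}, pages 259--272. North-Holland, 1985.

\bibitem{Pla18}
Thomas Place.
\newblock Separating regular languages with two quantifier alternations.
\newblock {\em Log.\ Methods Comput.\ Sci.}, 14(4), 2018. arXiv:1707.03295.

\bibitem{PZ19}
Thomas Place and Marc Zeitoun.
\newblock Going higher in first-order quantifier alternation hierarchies on words.
\newblock {\em J.\ ACM}, 66(2), 2019. arXiv:1707.05696.

\bibitem{PZ20}
Thomas Place and Marc Zeitoun.
\newblock Adding successor: A transfer theorem for separation and covering.
\newblock {\em ACM Trans.\ Comput.\ Log.}, 21(2), 2020. arXiv:1709.10052.

\bibitem{PZ24}
Thomas Place and Marc Zeitoun.
\newblock Dot-depth three, return of the J-class.
\newblock In {\em LICS 2024, Proceedings}, 2024. arXiv:2401.16195.

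\bibitem{Rab69}
Michael~O. Rabin.
\newblock Decidability of second-order theories and automata on infinite trees.
\newblock {\em Trans.\ Amer.\ Math.\ Soc.}, 141:1--35, 1969.

\bibitem{Rob71}
Abraham Robinson.
\newblock Infinite forcing in model theory.
\newblock In {\em Proceedings of the Second Scandinavian Logic Symposium}, pages 317--340. North-Holland, 1971.

\bibitem{Ros82}
Joseph~G. Rosenstein.
\newblock {\em Linear Orderings}.
\newblock Academic Press, 1982.

\bibitem{Sel02}
Victor~L. Selivanov.
\newblock Decidability of hierarchies of regular aperiodic languages.
\newblock {\em Algebra and Logic}, 41(5):337--348, 2002.

\bibitem{Sel18}
Victor~L. Selivanov.
\newblock Well quasiorders and hierarchy theory.
\newblock arXiv:1809.02941, 2018.

\bibitem{Str85}
Howard Straubing.
\newblock Finite semigroup varieties of the form $\mathbf{V}\ast\mathbf{D}$.
\newblock {\em J.\ Pure Appl.\ Algebra}, 36(1):53--94, 1985.

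\bibitem{Vau74}
Robert Vaught.
\newblock Invariant sets in topology and logic.
\newblock {\em Fund.\ Math.}, 82:269--294, 1974.

\end{thebibliography}

\end{document}
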